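\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Tight LP Rounding for Capacitated $k$-Center\\ with Uniform or Soft Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic 5-approximation for $k$-center with uniform hard capacities, improving the factor 6 that Khuller and Sussmann obtained in 1996. For arbitrary soft capacities we improve the factor from 9 to 7. Both ratios equal the integrality gap of the standard LP on connected graphs. We also show that the gap for uniform soft capacities is exactly 5. This determines the gap for three of the four variants studied by Cygan, Hajiaghayi and Khuller. The fourth, arbitrary hard capacities, remains open.

Our rounding shares a feature with Wong's algorithm for vertex cover with hard capacities: commit to a vertex early, but keep part of its assignment open to revision. As an application, we lower the ratios for all four variants when outliers are allowed.
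\end{abstract}

\section{Introduction}

The $k$-center problem asks for $k$ points of a metric space that minimize the largest distance from a point to its center. Its approximability has been known since the 1980s: the factor 2 is attainable and, unless P${}={}$NP, optimal \cite{Gon,HS}. The situation is much less clear when a center at $u$ may serve only $L_u$ points. Capacities are called \emph{uniform} if all $L_u$ are equal. They are \emph{hard} if a point can host only one center, and \emph{soft} if it can host several.

Bar-Ilan, Kortsarz and Peleg \cite{BKP} introduced the uniform problem and gave a 10-approximation. Khuller and Sussmann \cite{KS} lowered this to 6 for hard capacities and 5 for soft ones. To our knowledge neither bound has been improved since.

Cygan, Hajiaghayi and Khuller \cite{CHK} obtained the first constant factor for arbitrary capacities. They discovered that the standard LP, whose integrality gap is unbounded in general, has a constant gap on each connected component of the threshold graph. They showed that this gap is 5 or 6 for uniform hard capacities, 4 or 5 for uniform soft capacities, at most 11 for arbitrary soft capacities, and at least 7 for arbitrary hard capacities. An et al.\ \cite{An} then proved an upper bound of 9 for arbitrary hard capacities. Their rounding applies to soft capacities as well.

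\subsection{Our contribution}

We determine the first three of these gaps. The new upper bounds come from deterministic polynomial-time algorithms.

\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
Capacities & previous ratio & our ratio & previous gap & gap now\\
\hline\hline
uniform, hard & 6 \cite{KS} & \textbf{5} & 5 or 6 & \textbf{5}\\ \hline
arbitrary, soft & 9 \cite{An} & \textbf{7} & at most 9 & \textbf{7}\\ \hline
uniform, soft & 5 \cite{KS} & unchanged & 4 or 5 & \textbf{5}\\ \hline
arbitrary, hard & 9 \cite{An} & unchanged & 7, 8 or 9 & unchanged\\ \hline
\end{tabular}
\end{center}

With outliers, the known ratios for these four rows are 23, 25, 13 and 25, due to Cygan and Kociumaka \cite{CK}. We obtain 9, 13, 9 and 17.

Our method bears a resemblance to Wong's iterative rounding for vertex cover with hard capacities \cite{Wong}; Kao \cite{Kao} proved the same result independently. In Wong's algorithm, a vertex whose LP value reaches a threshold is certain to be selected, and a lower bound protects that decision. Some of its edges are fixed for good. The others stay fractional and are redistributed, by moving continuously until a constraint becomes tight.

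Our centers behave similarly. An open center must always hold a full unit of LP mass. Its long assignments are final, while its short ones can be undone to make room for mass that arrives later. We do not need the extreme point count of \cite{Wong}, because keeping the centers full already bounds their number.

\subsection{Other related works}

Passing leftovers up a tree, with a center trading its own load for that of its descendants, goes back to \cite{KS}. The transfers of Section 2, and the idea of saving an unopened vertex for a deferred decision, come from \cite{An}. Both papers fix their clusters before rounding. An et al.\ also obtain a 6-approximation when every capacity is $0$ or $L$, using additional preprocessing.

Our bounds are tight with respect to the LP only. The known hardness factors are 2 for uniform capacities and 3 for arbitrary ones \cite{CHK}. See \cite{GJ} for algorithms with running time exponential in $k$, and \cite{DHHL} for lower bounds on cluster sizes.

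\section{Preliminaries}

An instance consists of a finite metric space, capacities $L_u\in\mathbb Z_{\ge0}$, and an integer $k$ no larger than the number of points. A solution opens at most $k$ centers, forming a set in the hard case and a multiset in the soft case. It assigns every point to a center so that each center at $u$ receives at most $L_u$ points. We minimize the \emph{radius}, the largest distance from a point to its center.

For a guess $\tau$ of the radius, join two points if they are at distance at most $\tau$. Let $G=(V,E)$ be a connected component of this graph and $n=|V|$. We write $d$ for distance in $G$, $N[v]$ for the closed neighborhood of $v$, and $y(U)=\sum_{u\in U}y_u$. The standard relaxation \textbf{LP1} \cite{CHK,An} is
\begin{alignat*}{2}
\min\ & y(V)\\
\text{s.t. } & \textstyle\sum_{u\in N[v]}x_{uv}=1 &\quad& \forall v\in V\\
& x_{uv}\le y_u && \forall v\in V,\ u\in N[v]\\
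& \textstyle\sum_{v\in N[u]}x_{uv}\le L_uy_u && \forall u\in V\\
& x,y\ge0,
\end{alignat*}
together with $y\le1$ in the hard case. Its \emph{integrality gap} is the least $\gamma$ such that, for every connected $G$ and every feasible $(x,y)$, some solution with at most $\lceil y(V)\rceil$ centers has radius at most $\gamma$ in $G$. The first two constraints imply
\begin{equation}\label{eq:dom}
y(N[v])\ge1\qquad\forall v\in V.
\end{equation}

Following \cite{An}, call a multiset $S$ of vertices a \emph{distance-$r$ transfer} of $y$ if
\begin{equation}\label{eq:transfer}
\sum_{s\in S:\ d(s,U)\le r}L_s\ \ge\ \sum_{u\in U}L_uy_u\qquad\forall U\subseteq V.
\end{equation}

\begin{lem}[\cite{CHK,An}]\label{lem:reduce}
Suppose that for every connected $G$ and feasible $(x,y)$ we can find in polynomial time a distance-$r$ transfer of size $\lceil y(V)\rceil$, without repeated vertices in the hard case. Then the integrality gap is at most $r+1$, and there is an $(r+1)$-approximation.
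\end{lem}
\begin{proof}
By \eqref{eq:transfer} and the supply--demand theorem, the loads $\sum_vx_{uv}\le L_uy_u$ can be routed fractionally to centers within distance $r$ without exceeding any capacity. This gives a fractional assignment of radius $r+1$. Integrality of flows gives an integral one.

For the algorithm, try the pairwise distances $\tau$ in increasing order and solve LP1 on each component. Stop when all these LPs are feasible and their optima, each rounded up, sum to at most $k$. This happens no later than at the optimal radius. Rounding each component gives radius at most $(r+1)\tau$.
\end{proof}

We think of $y_u$ as divisible \emph{mass} belonging to $u$. At any moment, each part of it is either \emph{free} or \emph{placed} at an open center. Initially all mass is free. Suppose that in the end all mass is placed, each center holds at most one unit, and mass of $u$ lies only at centers $s$ with $d(u,s)\le r$ and $L_s\ge L_u$. Summing over the mass of $U$ then gives \eqref{eq:transfer}.

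Our basic operation is to \emph{exchange $a$ against $u$ at $s$}. It places free mass of $a$ at the center $s$, and frees mass of $u$ from $s$ at the same rate, until one of the two runs out. The total held by $s$ does not change.

Both algorithms use an order $v_1\prec\dots\prec v_n$ of $V$ in which every $v\ne v_1$ has an earlier neighbor. The \emph{parent} $p(v)$ is the \emph{earliest} neighbor of $v$. This defines a spanning tree rooted at $v_1$, and
\begin{equation}\label{eq:parent}
p(u)\preceq v\qquad\text{for all }u\in N[v]\setminus\{v_1\}.
\end{equation}
Vertices are processed in reverse order, one per iteration. A vertex counts as processed once its iteration has ended. We call $u$ \emph{live} if $u=v_1$ or $p(u)$ is unprocessed. By \eqref{eq:parent}, all of $N[v]$ is live as long as $v$ is unprocessed.

\section{5-approximation for Uniform Hard Capacities}

Let $y\in[0,1]^V$ satisfy \eqref{eq:dom}. We shall place all mass within distance 4, using $\lceil y(V)\rceil$ distinct centers. Any order as above will do.

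\paragraph{Keeping short assignments revisable}
When we reach $v$, the free mass below it belongs to its children and grandchildren. We call the former \emph{near} and the latter \emph{far}. The far mass must be placed now. Whole units go to \emph{sealed} centers, whose contents never change again. For the remainder we may open $v$ itself as an \emph{anchor} and fill it up from $N[v]$.

Earlier anchors may already hold the mass of $N[v]$. However, an anchor holds live mass only within distance 1, so such an anchor is within distance $2+1+1$ of our far mass, and we can exchange. Either all far mass gets placed in this way, or all of $N[v]$ becomes free and $v$ can be filled.

\paragraph{Keeping a spare vertex}
Hard capacities require a different vertex for every sealed center. So a vertex that becomes an anchor, or leaves free mass on its children, also keeps an unopened descendant in reserve.

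\paragraph{Algorithm}
We use the following notation.
\begin{itemize}
\item $f(u)$ is the amount of free mass of $u$.
\item The \emph{residue} of $c$ is the free mass of its children. Its amount is $\rho(c)$.
\item A processed live vertex $c$ is \emph{marked} if it is an anchor or $\rho(c)>0$. It then has a \emph{spare} $\sigma(c)$.
\item The set $\Pi(c)$ contains $c$ if $c$ is not an anchor, and contains $\sigma(c)$ if $c$ is marked.
\end{itemize}

\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
\begin{center}\textbf{Rounding for Uniform Hard Capacities}\end{center}
For $v=v_n,\dots,v_1$:
\begin{enumerate}
\item Let $c_1,\dots,c_t$ be the children of $v$ with positive residue. Let $\Pi$ be the union of $\Pi(c)$ over all children $c$ of $v$. Lay out on a line the residues of $c_1,\dots,c_t$ in this order, followed by the near mass. Let $M$ be the total. Cut the line from the left into $\lfloor M\rfloor$ unit \emph{blocks} and a \emph{tail} of amount $\varphi<1$.

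If $\varphi>0$, let $\sigma(v)$ be $c_t$ when $t\ge1$, and any vertex of $\Pi$ when $t=0$.
\item From left to right, place each block at a new sealed center, chosen as follows.
\begin{enumerate}
\item If it meets two or more residues, use $c_i$ for the least $i$ whose residue it meets.
\item If it meets exactly one residue, use $\sigma(c_t)$.
\item Otherwise use any unopened vertex of $\Pi$, avoiding $\sigma(v)$ if $\varphi>0$.
\end{enumerate}
\item While a grandchild $a$ of $v$ has free mass and an anchor $s$ holds mass of some $u\in N[v]$, exchange $a$ against $u$ at $s$.
\item If a grandchild still has free mass, open $v$ as an anchor. Place there all free mass of the children and grandchildren of $v$. Add free mass of $N[v]$ until $v$ holds one unit.
\end{enumerate}
Finally, place any remaining free mass at vertices of $\Pi(v_1)$, filling one to a unit before opening the next.
\end{minipage}}
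\end{center}

\paragraph{Analysis}
We show that the following statements hold between iterations.
\begin{itemize}
\item[(A)] Every open center is a processed vertex. It holds exactly one unit, all from vertices within distance 4.
\item[(B)] The placed mass of a live vertex $u$ lies only at anchors in $N[u]$.
\item[(C)] Let $c$ be processed and live. Among its proper descendants only its children have free mass, and $\rho(c)<1$. The vertices of $\Pi(c)$ are unopened. If $c$ is marked, $\sigma(c)$ is a child or grandchild of $c$. If $c$ is an anchor, $\rho(c)=0$ and $\sigma(c)$ is a child of $c$.
\end{itemize}
Statement (C) and $f(c)\le y_c\le1$ give
\begin{equation}\label{eq:pool}
\rho(c)+f(c)\le|\Pi(c)|.
\end{equation}
Indeed, $|\Pi(c)|=2$ if $\rho(c)>0$, and $|\Pi(c)|=1$ otherwise.

We first check that there are enough vertices for the sealed centers.

\begin{lem}\label{lem:seal}
Suppose (A)--(C) hold when the iteration of $v$ begins. Then steps 1 and 2 are well defined. The blocks receive distinct, previously unopened centers other than $\sigma(v)$, and each block is within distance 4 of its center. If $\varphi>0$, then $\sigma(v)$ is a child or grandchild of $v$.
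\end{lem}
\begin{proof}
The children of $v$ are processed and live. Their sets $\Pi(c)$ lie in disjoint subtrees, so \eqref{eq:pool} gives $M\le|\Pi|$. If $\varphi>0$, it follows that $\lfloor M\rfloor\le|\Pi|-1$. All vertices of $\Pi$ are unopened and within distance 3 of $v$. When $t=0$, every marked child is an anchor, so $\Pi$ consists of children and grandchildren of $v$. When $t\ge1$, the spare $c_t$ is a child. This proves the last claim.

A block of type (a) that is given $c_i$ has $i<t$, and its interior contains the point where the residue of $c_i$ ends. These blocks therefore receive distinct centers, none of them $c_t$. Their mass is within distance 2 of $v$, hence within distance 3 of $c_i$.

Every residue is smaller than one unit, so a block of type (b) also contains near mass. Its interior thus contains the point where the residue of $c_t$ ends, and there is at most one such block. Both its mass and $\sigma(c_t)$ are within distance 2 of $c_t$. The vertex $\sigma(c_t)$ is not a child of $v$, so it differs from all the $c_i$.

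Blocks of types (a) and (b) use distinct vertices of $\Pi$ other than $\sigma(v)$. By the count above, enough vertices remain for type (c). A block of type (c) has only near mass, which is within distance $1+3$ of every vertex of $\Pi$.
\end{proof}

Next we check the exchanges and the new anchor.

\begin{lem}\label{lem:inv}
Every iteration is well defined and preserves (A)--(C).
\end{lem}
\begin{proof}
The statements hold initially. Consider the iteration of $v$. Step 2 places only mass of children and grandchildren of $v$, none of which is live after the iteration. If the tail contains no far mass, steps 3 and 4 do nothing and $\rho(v)=\varphi$. Lemma \ref{lem:seal} then gives (A), (B), and (C) for $v$.

Now suppose that the tail contains far mass. Then $t\ge1$, so $\sigma(v)=c_t$ is an unopened child of $v$. Near mass comes last on the line, so step 2 has placed none of it. By \eqref{eq:parent}, no grandchild of $v$ belongs to $N[v]$. Hence, at the start of step 3, the placed mass of every $u\in N[v]$ still lies only at anchors in $N[u]$.

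Each exchange in step 3 therefore satisfies
\[
d(a,s)\le d(a,v)+d(v,u)+d(u,s)\le2+1+1=4.
\]
It keeps $s$ full and places only mass of the non-live vertex $a$, so (A) and (B) persist. It frees exactly as much as it places. The total free mass of the children and grandchildren of $v$ thus stays at most $\varphi$.

If step 3 exhausts the far mass, then $\rho(v)\le\varphi<1$ and (C) holds for $v$. Otherwise it has freed all mass of $N[v]$, which is at least one unit by \eqref{eq:dom}. The vertex $v$ is unopened by (A). Step 4 first places at most $\varphi<1$ at $v$ and can then complete the unit. All this mass is within distance 2 of $v$, and its live part belongs to $N[v]$. Afterwards $\rho(v)=0$. So (A), (B), and (C) for $v$ hold again.

It remains to verify (C) for any other vertex $c$ that is processed and live after the iteration. Its subtree is disjoint from that of $v$, so nothing in it was opened. Free mass changed only in the subtree of $v$ and in $N[v]$. The vertices of $N[v]$ were live, whereas the proper descendants of $c$ were not. Hence (C) for $c$ is unaffected.
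\end{proof}

The main result follows.

\begin{thm}\label{thm:uniform}
Let $G$ be connected, let the capacities be uniform, and let $y\in[0,1]^V$ be rational and satisfy \eqref{eq:dom}. A set of $\lceil y(V)\rceil$ vertices that is a distance-4 transfer of $y$ can be found in polynomial time. Consequently, $k$-center with uniform hard capacities has a 5-approximation.
\end{thm}
\begin{proof}
After the last iteration, only $v_1$ and its children have free mass. By \eqref{eq:pool} this mass fits into the unopened vertices of $\Pi(v_1)$, which are within distance 3 of it. All mass is now placed within distance 4, and no vertex was opened twice. Every center is nonempty, and all but at most one hold exactly one unit. So there are $\lceil y(V)\rceil$ centers.

An exchange exhausts either the free mass of a grandchild or the mass of some $u\in N[v]$ at some anchor. Neither quantity increases during step 3, so each iteration makes $O(n^2)$ exchanges. All amounts are multiples of $1/D$, where $D$ is a common denominator of $y$. The running time is therefore polynomial, and Lemma \ref{lem:reduce} applies with $r=4$.
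\end{proof}

\section{7-approximation for Arbitrary Soft Capacities}

Soft capacities remove the need for spares. The new difficulty is that an exchange may place mass of a high-capacity vertex at an anchor of low capacity. We rule this out by choosing the order carefully.

\paragraph{Ordering by local capacity}
Let $\kappa(v)=\max_{u\in N[v]}L_u$. Let $g(v)$ be a vertex of largest capacity within distance 2 of $v$, so that
\begin{equation}\label{eq:g}
L_{g(v)}=\max_{z\in N[v]}\kappa(z).
\end{equation}
We grow the order as in Prim's algorithm. Choose $v_1$ arbitrarily. For $i>1$, let $v_i$ have the \emph{smallest} $\kappa$ among the vertices outside $\{v_1,\dots,v_{i-1}\}$ that have a neighbor in this set.

\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
\begin{center}\textbf{Rounding for Arbitrary Soft Capacities}\end{center}
For $c=v_n,\dots,v_2$, with $v=p(c)$:
\begin{enumerate}
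\item While the children of $c$ have at least one unit of free mass in total, place one unit of it at a new sealed center at $g(v)$.
\item While a child $a$ of $c$ has free mass and an anchor $s$ holds mass of some $u\in N[v]$, exchange $a$ against $u$ at $s$.
\item If a child of $c$ still has free mass, open a new anchor at $g(v)$ and call $v$ its \emph{base}. Place there all free mass of the children of $c$. Complete the unit with free mass of $N[v]$.
\end{enumerate}
Finally, place any remaining free mass at new centers at $g(v_1)$, filling one to a unit before opening the next.
\end{minipage}}
\end{center}

The first lemma parallels Lemma \ref{lem:inv}.

\begin{lem}\label{lem:softinv}
The algorithm is well defined. Between iterations, every center holds exactly one unit, only live vertices have free mass, and the placed mass of a live vertex $u$ lies only at anchors whose base is in $N[u]$.
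\end{lem}
\begin{proof}
We use induction. The vertices that cease to be live in the iteration of $c$ are the children of $c$. By \eqref{eq:parent} and $v\prec c$, the set $N[v]$ contains none of them and remains live. Steps 1 and 2 place only mass of these children, and free only mass of $N[v]$. If step 3 opens an anchor, the children have less than one unit of free mass, and step 2 has freed all of $N[v]$. By \eqref{eq:dom} the anchor can be filled, and its filling comes from the neighborhood of its base. In every case the children end with no free mass.
\end{proof}

The second lemma is where the order matters.

\begin{lem}\label{lem:softcap}
Whenever mass of a vertex $a$ is placed at a center $s$, we have $d(a,s)\le6$ and $L_s\ge L_a$.
\end{lem}
\begin{proof}
In steps 1 and 3 we have $d(a,v)\le2$ and $s=g(v)$, so both claims hold. The same is true of the final placement, with $v_1$ in place of $v$.

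Consider an exchange in the iteration of $c$. The anchor $s$ was opened in the iteration of some $c'\succ c$. Its base is $w=p(c')$ and its location is $g(w)$. By Lemma \ref{lem:softinv}, $u\in N[v]\cap N[w]$. Therefore
\[
d(a,s)\le d(a,v)+d(v,w)+d(w,g(w))\le2+2+2=6.
\]

Let $A$ be the set of vertices preceding $c$. In the sequence $v,u,w,c'$, consecutive vertices are equal or adjacent. The first is in $A$ and the last is not. Let $z$ be the first one outside $A$. It has a neighbor in $A$, so it was a candidate when $c$ was added to the order. Hence $\kappa(z)\ge\kappa(c)$. Also $z\in\{u,w,c'\}\subseteq N[w]$. Since $a\in N[c]$, equation \eqref{eq:g} gives
\[
L_s=L_{g(w)}\ge\kappa(z)\ge\kappa(c)\ge L_a.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:soft}
Let $G$ be connected, with arbitrary capacities, and let $y\ge0$ be rational and satisfy \eqref{eq:dom}. A multiset of size $\lceil y(V)\rceil$ that is a distance-6 transfer of $y$ can be found in time polynomial in the input size and $y(V)$. Consequently, $k$-center with arbitrary soft capacities has a 7-approximation.
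\end{thm}
\begin{proof}
By Lemma \ref{lem:softinv}, only $v_1$ and its children have free mass after the loop. In the end every center is nonempty and all but at most one are full, so there are $\lceil y(V)\rceil$ of them. By Lemma \ref{lem:softcap} they form a distance-6 transfer. The number of exchanges and the sizes of the numbers are bounded as in Theorem \ref{thm:uniform}. Lemma \ref{lem:reduce} only needs to round vectors with $y(V)\le k$, and it applies with $r=6$.
\end{proof}

\section{Matching Integrality Gaps}

We give two instances in which $y\le1$, yet no good solution exists even with soft capacities. Each therefore serves for both the hard and the soft problem. The bounds of 5 and 7 for hard capacities are already in \cite{CHK}; our purpose is to obtain them for soft capacities.

In both instances $y$ satisfies \eqref{eq:dom} and we set $x_{uv}=y_u/y(N[v])$ for $u\in N[v]$. Only the capacity constraints then need checking. A \emph{twin} of a vertex is a new vertex adjacent to it and to all of its neighbors.

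\begin{lem}\label{lem:gap5}
For uniform capacities, hard or soft, the integrality gap is at least 5.
\end{lem}
\begin{proof}
Let the common capacity be $L=160$. Start with a clique $U$ on six vertices. For each of the 20 triples $T\subseteq U$ add a \emph{leg}, built as follows. Take a path $t_1,\dots,t_6$ and join $t_1$ to the vertices of $T$. Attach a set $P$ of $L$ new vertices to $t_3$ and a set $Q$ of $L+1$ new vertices to $t_6$. Finally add twins $t_3'$ and $t_6'$.

Set $y=1/3$ on $U$, $y=1$ on each $t_3$ and $t_6$, $y=4/L$ on each twin, and $y=0$ elsewhere. Then \eqref{eq:dom} holds and $y(V)=2+20(2+8/L)=43$. Each $u\in\{t_3,t_3',t_6,t_6'\}$ has $|N[u]|=L+4$, and $y(N[v])=1+4/L$ for every $v\in N[u]$. Its load is thus exactly $Ly_u$. Each $u\in U$ has $|N[u]|=16$ and load at most $16y_u$. So $(x,y)$ is feasible.

Consider a solution of radius 4. The set $Q$ is at distance 7 from $U$, so every leg contains at least two centers. The only vertices outside the leg within distance 4 of $P\cup Q$ are those of $T$. Since $|P\cup Q|=2L+1$, the leg contains at least three centers unless $T$ hosts one. If exactly $j$ vertices of $U$ host centers, the number of centers is therefore at least
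\[
40+j+\binom{6-j}{3}\ \ge\ 44.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:gap7}
For arbitrary capacities, hard or soft, the integrality gap is at least 7.
\end{lem}
\begin{proof}
Take a vertex $z$ of capacity 4 with three legs. A leg consists of a path $z,a,b,t$, a set $P$ of 93 vertices attached to $t$, and a twin $t'$. Give $t$ and $t'$ capacity 72, and the other new vertices capacity 0. Set $y_z=y_t=1$, $y_{t'}=1/3$, and $y=0$ elsewhere. Since $|N[z]|=4$ and $|N[t]|=96=72\cdot\frac43$, this is feasible, and $y(V)=5$.

The vertices of positive capacity within distance 6 of $P$ are $z$ and the two vertices $t,t'$ of the same leg. In a solution with five centers, those at $z$ serve at most 20 vertices. At radius 6, each leg must then serve at least 73 vertices of $P$ itself, which takes two centers. The three legs need six centers, a contradiction.
\end{proof}

\begin{thm}
The integrality gap of LP1 on connected graphs is exactly 5 for uniform hard capacities, exactly 5 for uniform soft capacities, and exactly 7 for arbitrary soft capacities.
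\end{thm}
\begin{proof}
The lower bounds are Lemmas \ref{lem:gap5} and \ref{lem:gap7}. Theorems \ref{thm:uniform} and \ref{thm:soft} give the first and third upper bounds. The upper bound of 5 for uniform soft capacities is proved in \cite{CHK}, by analyzing the algorithm of \cite{KS}.
\end{proof}

\section{Extension to Outliers}

Our rounding theorems use \eqref{eq:dom} but not the assignment $x$, so they also apply to \emph{capacitated $k$-supplier with outliers}. Here the metric contains a set of facilities and a set of clients. We must open at most $k$ facilities and serve at least $q\ge1$ clients. When the two sets coincide, this is capacitated $k$-center with outliers.

Fix a guess $\tau$. Let $\Gamma(u)$ be the set of clients within distance $\tau$ of facility $u$, and let $\ell_u=\min\{L_u,|\Gamma(u)|\}$. Discard the facilities with $\ell_u=0$ and list the others by non-increasing $\ell_u$. For a prefix $P$ of the list, let $H_P$ be the graph on $P$ that joins $u$ and $v$ when $\Gamma(u)\cap\Gamma(v)\ne\emptyset$. The next lemma uses the swapping argument of Cygan and Kociumaka \cite{CK}, applied to a whole prefix instead of a well-separated subset.

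\begin{lem}\label{lem:prefix}
If a solution of radius $\tau$ exists, then there are such a solution and a prefix $P$ with the following property: all centers lie in $P$, and every closed neighborhood of $H_P$ contains a center.
\end{lem}
\begin{proof}
Take a solution that minimizes the sum of the list positions of its centers. Let $P$ end at its last center $o$. Suppose the closed neighborhood of some $v\in P$ contains no center. Then $v$ precedes $o$, and no client of $\Gamma(v)$ is served. Close one center at $o$, losing at most $\ell_o$ clients. Open $v$ and serve $\ell_v\ge\ell_o$ clients of $\Gamma(v)$. This lowers the sum, a contradiction.
\end{proof}

For arbitrary hard capacities we also need the rounding theorem of An et al.\ \cite{An}. It states that, given a feasible solution of the hard LP1 on a connected graph with $y(V)$ an integer, one can find in polynomial time a set of $y(V)$ vertices that is a distance-8 transfer of $y$.

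\begin{thm}
Capacitated $k$-supplier with outliers has a 9-approximation for uniform capacities (hard or soft), a 13-approximation for arbitrary soft capacities, and a 17-approximation for arbitrary hard capacities.
\end{thm}
\begin{proof}
We may assume $k\le q$. The uniform soft case reduces to the uniform hard case by making $k$ copies of each facility.

Try every $\tau$ and every prefix $P$. For each component $K$ of $H_P$ and each integer $j\le k$, maximize $\sum_{u\in K,\,v\in\Gamma(u)}x_{uv}$ subject to
\[
y(K)=j,\qquad \sum_u x_{uv}\le1\ \ \forall v,\qquad \sum_v x_{uv}\le L_uy_u\ \ \forall u,\qquad x,y\ge0,
\]
together with \eqref{eq:dom} in the graph $K$, and $y\le1$ in the hard case. A knapsack dynamic program chooses a feasible $j$ for every component, with sum at most $k$, so as to maximize the total value. For the optimal $\tau$ and the prefix of Lemma \ref{lem:prefix}, this value is at least $q$. Take the least $\tau$ for which some prefix reaches $q$.

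Round $y$ in each $K$ to a distance-$r$ transfer of size $j$. Theorem \ref{thm:uniform} gives $r=4$ in the uniform case, and Theorem \ref{thm:soft} gives $r=6$ in the soft case. In the remaining case, multiply all capacities by $|K|$, which does not affect \eqref{eq:transfer}. Since every $L_u\ge1$, the values $y_u/y(N[v])$ then complete $y$ to a feasible solution of LP1 on the graph $K$. The theorem of \cite{An} gives $r=8$.

An edge of $H_P$ has metric length at most $2\tau$. Rerouting the loads as in Lemma \ref{lem:reduce} gives a fractional assignment of value at least $q$ and radius at most $(2r+1)\tau$. Integrality of flows completes the proof.
\end{proof}

\section{Open Problem}

For arbitrary hard capacities without outliers we have not improved on \cite{An}, and the gap may still be 7, 8 or 9. Our two algorithms do not combine directly. The order of Section 4 relies on opening $g(v)$ as often as needed, while the spares of Section 3 may have small capacity. Is the gap 7 in this case too? For the other three variants, any further improvement must use a stronger lower bound than LP1 on connected components.

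\end{document}
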